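\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\sn}{\par\smallskip\noindent}

\begin{document}
\title[Valuations of finite depth]{Henselian rationality and local uniformization for valuations of finite depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We eliminate the defect from a class of valued function fields of arbitrary dimension and arbitrary characteristic $p>0$. A valuation of rank one has finite depth if there is a transcendence basis in which the distance of each element from the algebraic closure of its predecessors is approached by elements of bounded degree. Such a valuation can have any transcendence defect, and nothing is assumed about the function field as a finite extension of the rational function field. We prove that these valuations admit local uniformization over every perfect field. For the same class we extend the Henselian Rationality Theorem over algebraically closed valued fields from transcendence degree one to any transcendence degree. The main tool is an optimal approximation theorem for orbits of unipotent groups.
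\end{abstract}
\maketitle

\section{Introduction}
All fields in this paper have characteristic $p>0$, and all valuations $v$ have rank at most one. We write them multiplicatively, as $|a|$. A valued field $K$ has valuation ring $\cO_K$, residue field $Kv$, completion $K^c$, henselization $K^h$ and algebraic closure $\tilde K$. The \textbf{distance} of an element $x$ from a subset $S$ of a valued field is the real number
\[
\dist(x,S)\>:=\>\inf\{|x-c|\mid c\in S\}\>.
\]

Blaszczok and Kuhlmann \cite{BK} count distances in order to understand the defect of finite extensions. Behind their work are two open problems on valued function fields $F|k$, both of which ask for the defect to be eliminated:
\sn
$\bullet$ \ \textbf{local uniformization}: is $\cO_F$ a union of smooth $k$-algebras when $k$ is perfect and trivially valued?
\sn
$\bullet$ \ \textbf{elimination of ramification}: is there a transcendence basis $T$ such that $F^h|k(T)^h$ is unramified? For immediate $F|k$ this means that $F^h=k(T)^h$, and is called \textbf{henselian rationality}.

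\smallskip
Local uniformization can be reduced to rank one \cite{NS}. It holds in dimension at most three \cite{CP}, and in general after a purely inseparable extension of $F$ \cite{Te2}. Without extending $F$, Knaf and Kuhlmann proved it in all dimensions for Abhyankar valuations \cite{KK1}, and for function fields lying in the completion of a subfield on which the valuation is Abhyankar \cite{KK2}. In these two cases the completion of $F$ is a defectless field. Likewise, the reduction of multiplicity by Cutkosky and Mourtada \cite{CM} starts from a defectless projection.

Henselian rationality is known in transcendence degree one over tame fields \cite{Ku3}; see \cite{Te1,DL} for other approaches and \cite{DG} for recent work over perfect fields. In \cite[Section~2.1]{Te1}, Temkin expects elimination of ramification over separably closed valued fields in every transcendence degree, and notes that this is open beyond degree one. Induction on the transcendence degree does not work, because the intermediate fields are imperfect, and over an imperfect field henselian rationality can fail even if that field is defectless \cite{Ku1}.

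We solve both problems for the following class of valuations. An element $x$ has \textbf{finite depth} over $K$ if there is a number $N$ such that for every $a\in\tilde K$ there is $b\in\tilde K$ with
\[
[K(b):K]\leq N\quad\mbox{ and }\quad |x-b|\leq|x-a|\>.
\]
(In terms of key polynomials, their degrees are bounded; cf.\ \cite{Na}. Limit key polynomials are allowed.) A valued function field $F|k$ has \textbf{finite depth} if it has a transcendence basis $x_1,\ldots,x_d$ such that each $x_i$ has finite depth over $k(x_1,\ldots,x_{i-1})^c$. This puts no condition on the finite extension $F|k(x_1,\ldots,x_d)$ or on its defect.

\begin{theorem}\label{MT1}
Let $F$ be a function field over a perfect field $k$, with a valuation of rank one and finite depth which is trivial on $k$. Then every finite set $Z\subset\cO_F\setminus\{0\}$ is contained in a smooth $k$-algebra $R\subseteq\cO_F$ with quotient field $F$. Moreover, $R$ can be chosen so that in its local ring at the center of the valuation, all elements of $Z$ are units times monomials in one regular system of parameters.
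\end{theorem}

This contains the rank one case of the results of Knaf and Kuhlmann over perfect fields. It also applies to valuations of arbitrarily large transcendence defect whose completions have extensions of arbitrarily large defect, see Example~\ref{ex}. We derive it from a structure theorem. Nonzero elements $t_1,\ldots,t_r$ will be called \textbf{Gauss} over $K$ if $|\sum a_\alpha t^\alpha|=\max|a_\alpha t^\alpha|$ for all polynomials over $K$.

\begin{theorem}\label{MT2}
Let $k$ be perfect and trivially valued, or algebraically closed. Let $F|k$ be a valued function field of finite depth. Then $F|k$ has a transcendence basis $t_1,\ldots,t_r,x_1,\ldots,x_s$, with $t$ Gauss over $k$, such that
\[
F^h\>=\>K_1(x_1,\ldots,x_s)^h
\]
for a finite unramified extension $K_1$ of $k(t)$, and each $x_i$ is a limit of a pseudo Cauchy sequence of transcendental type in $K_1(x_1,\ldots,x_{i-1})$. Every finite subset of $\cO_F$ lies in a smooth $\cO_{k(t)}$-subalgebra of $\cO_F$ with quotient field $F$. In particular, if $F|k$ is immediate, then it is henselian rational.
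\end{theorem}

We do not solve the two problems in general. Finite depth forces the value group and the residue field to be finitely generated over those of $k$, and our method does not cover valuations of infinite depth.

The central case of the proof is an extension $z^p=f(x_1,\ldots,x_n)$. We regard $x_1,\ldots,x_j$ as constants and pass to an ultrapower of the field they generate. Suppose that the distances of the remaining variables are attained there. Then the equation has a reduction, on which a unipotent group of coordinate changes acts. If a copy of the additive group $\Ga$ fixes the reduction, then a small perturbation of the function field is ruled, and we can split off a variable. If not, then optimal approximation shows that the distances are still attained when $x_j$ is also treated as a variable. So we can lower $j$, and we show that the second alternative is impossible for $j=0$. This is carried out in Section~\ref{sectmain}.

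The approximation theorem is proved in Section~\ref{sectapp}. It builds on the optimal approximation property of van den Dries and Kuhlmann \cite{DK}, on Tits' theory of unipotent groups \cite[Appendix~B]{CGP}, and on the familiar fact that Cartier operators lower degrees. We also use the Generalized Stability Theorem \cite{Ku2} and Temkin's theorem on analytic curves \cite{Te2}.

\section{Preliminaries}
\textbf{Throughout, $k$ is a valued field which is perfect and trivially valued, or algebraically closed.} Isomorphisms of valued fields over $k$ are understood to be isometric and $k$-linear. We fix extensions of the valuations to algebraic closures. For normed vector spaces and Weierstrass division we refer to \cite{BGR}.

An extension of valued fields is \textbf{transcendentally immediate} if its residue field extension is algebraic and its value group extension is torsion, that is, if it contains no Gauss element. A valued function field $E|C$ is \textbf{Abhyankar} if it has a Gauss transcendence basis. By the Generalized Stability Theorem \cite{Ku2}, if $E|C$ is Abhyankar and $C$ is a defectless field, then so is $E$.

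\subsection{Distances and pure elements}
We denote by $D(x,\rho)$ the closed ball of radius $\rho>0$ around $x$. For a polynomial $P=\sum P_i(x)(X-x)^i=b\prod(X-a_l)$ we have the multiplicative norm
\begin{equation}\label{gauss}
|P|_{x,\rho}\>:=\>\max_i|P_i(x)|\rho^i\>=\>|b|\prod_l\max\{|x-a_l|,\rho\}\>,
\end{equation}
which depends only on $D(x,\rho)$. The polynomial has no root in this ball if and only if
\begin{equation}\label{noroot}
|P_i(x)|\rho^i<|P(x)|\quad\mbox{ for all }i\geq1\>.
\end{equation}
The next lemma is well known from the theory of minimal pairs \cite{APZ}.

\begin{lemma}\label{expand}
Let $\alpha$ be of minimal degree over $K$ in $\tilde K\cap D(x,\rho)$, with minimal polynomial $Q$. If $P=\sum g_iQ^i$ with $g_i\in K[X]$ and $\deg g_i<\deg Q$, then
\[
|P|_{x,\rho}\>=\>\max_i|g_i(\alpha)|\,|Q|_{x,\rho}^i\>.
\]
\end{lemma}
\begin{proof}
A nonzero $g_i$ has no root in the ball, so $|g_i|_{x,\rho}=|g_i(\alpha)|$. Hence $|g_0|_{x,\rho}=|P(\alpha)|\leq|P|_{x,\rho}$, and therefore $|P|_{x,\rho}=\max\{|g_0|_{x,\rho},|P-g_0|_{x,\rho}\}$. Now apply induction to $(P-g_0)/Q$.
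\end{proof}

If $x\notin\tilde K$ attains its distance $\rho$ from $\tilde K$, then $|P(x)|=|P|_{x,\rho}$ for all $P\in K[X]$, and so $Q(x)$ is Gauss over $K$. Thus in a transcendentally immediate extension of $K$, no transcendental element attains its distance from $\tilde K$.

We call $x$ \textbf{pure} over $K$ if $r:=\dist(x,K)>0$ and $|x-a|>r$ for all $a\in\tilde K$. In the language of \cite{Ka}, $x$ is then a limit of a pseudo Cauchy sequence of transcendental type which is not a Cauchy sequence.

\begin{lemma}\label{pure}
Let $x$ be pure over $K$.
\sn
a) The extension $K(x)|K$ is immediate, $K[x]$ is dense in $K(x)$, and $|K^\times|$ is dense in $\mathbb{R}_{>0}$.
\sn
b) The element $x$ is pure over $K^c$ and over every algebraic extension of $K$.
\sn
c) If $t$ is Gauss over $K(x)$, then $x$ is pure over $K(t)$.
\end{lemma}
\begin{proof}
a): A nonzero $P\in K[X]$ has no root in some ball $D(x,\rho)$ with $\rho>r$. For $c\in K$ in this ball, $P(x)=P(c)(1+h)$ with $h\in K[x]$ and $|h|<1$. This gives the first two assertions. The third holds since the values $|x-c|\in|K^\times|$ accumulate at $r$.
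\sn
b): This holds because $\tilde K$ is dense in the algebraic closure of $K^c$.
\sn
c): Condition (\ref{noroot}) with $\rho=r$ holds for all nonzero $P\in K[X]$. Expanding in powers of $t$, we see that it holds for all nonzero $P\in K[t][X]$.
\end{proof}

A complete valued field is \textbf{pure of length $n$} if it has the form $K_0(x_1,\ldots,x_n)^c$, where $K_0|k$ is an Abhyankar function field and each $x_i$ is pure over $K_0(x_1,\ldots,x_{i-1})$.

\subsection{Perturbation of $p$-bases}
Let $L$ be a complete field of finite $p$-degree. This includes all completions of function fields over $k$ and their finite extensions, because finite extensions of the complete field $L^p$ are closed. For a $p$-basis $\xi=(\xi_1,\ldots,\xi_d)$ and a power $q$ of $p$, each $a\in L$ has a unique expansion
\begin{equation}\label{qexp}
a\>=\>\sum_{0\leq\alpha_i<q}a_\alpha^q\,\xi^\alpha\>.
\end{equation}
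We call $\xi$ \textbf{$\lambda$-orthogonal} if $|a_\alpha^p\xi^\alpha|\leq\lambda|a|$ always holds for $q=p$. Every $p$-basis is $\lambda$-orthogonal for some $\lambda\geq 1$. By iteration we then obtain, for every $q$,
\begin{equation}\label{qbound}
|a_\alpha^q\xi^\alpha|\>\leq\>\lambda^{(q-1)/(p-1)}|a|\>\leq\>\lambda^{2q/p}|a|\>.
\end{equation}

\begin{lemma}\label{pbasis}
For every $\lambda>1$, the field $L$ has a $\lambda$-orthogonal $p$-basis. Given $f\in L\setminus L^p$, we can choose it with $\xi_1\in f+L^p$.
\end{lemma}
\begin{proof}
Let $E$ be complete, $\xi\notin E$, $\xi^p\in E$ and $r=\dist(\xi,E)$. If $a$ has degree less than $p$ over $E$, then all its conjugates have the same distance from $\xi$, and their mean lies in $E$. Hence $|\xi-a|\geq r$. For $P=\sum_{i<p}b_iX^i\in E[X]$, formula (\ref{gauss}) now gives
\[
|P(\xi)|\>=\>|P|_{\xi,r}\>\geq\>(r/|\xi|)^{p-1}|P|_{\xi,|\xi|}\>=\>(r/|\xi|)^{p-1}\max_i|b_i\xi^i|\>.
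\]
By subtracting an element of $E$ from $\xi$ we can make $r/|\xi|$ as close to $1$ as we like. Apply this to each step of a tower of extensions of degree $p$ from $L^p$ to $L$, beginning with $L^p(f)$.
\end{proof}

The following is Cohen's construction of a coefficient field, with estimates.

\begin{lemma}\label{section}
Let $A$ be a $k$-algebra with two multiplicative norms $|\cdot|_1\leq|\cdot|_0$, and let $A\to L$ be a surjection of $k$-algebras with kernel $I$. Assume that every $a\in L$ has a lift $\tilde a$ with $|\tilde a|_0\leq|a|$, and that $|h|_1\leq\theta^m|h|_0$ for all $m$ and $h\in I^m$. Let $\xi$ be $\lambda$-orthogonal with $\lambda^2\theta<1$, and let $\eta_i$ be lifts of the $\xi_i$ with $|\eta_i|_0\leq|\xi_i|$. Then there is a $k$-algebra homomorphism $\sigma$ from $L$ to the completion of $(A,|\cdot|_1)$ such that
\[
\sigma(\xi_i)=\eta_i\quad\mbox{ and }\quad|\sigma(a)-\tilde a|_1\leq\lambda^2\theta\,|a|\>.
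\]
\end{lemma}
\begin{proof}
With the notation of (\ref{qexp}), set $\sigma_q(a)=\sum\tilde a_\alpha^q\eta^\alpha$. The map $b^q\mapsto\tilde b^q$ is a homomorphism $L^q\to A/I^q$. It follows that $\sigma_q$ induces the unique homomorphic section $L\to A/I^q$ sending $\xi_i$ to $\eta_i$; it is $k$-linear because $k$ is perfect. By uniqueness, $\sigma_{pq}(a)-\sigma_q(a)\in I^q$. Hence (\ref{qbound}) yields
\[
|\sigma_{pq}(a)-\sigma_q(a)|_1\>\leq\>(\lambda^2\theta)^q|a|\>.
\]
The same estimate shows that the failure of $\sigma_q$ to be additive, multiplicative and $k$-linear tends to zero. As $\sigma_1(a)=\tilde a$, the limit of the $\sigma_q$ has the required properties.
\end{proof}

\begin{corollary}\label{perturb}
a) Let $\xi$ be $\lambda$-orthogonal, and take $u_i\in L$ with $|u_i|<\lambda^{-2}$. Then there is an automorphism of the valued field $L$ over $k$ which sends each $\xi_i$ to $\xi_i(1+u_i)$.
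\sn
b) If $f,f'\in L$ and $|f-f'|<\dist(f,L^p)$, then $L(f^{1/p})$ and $L(f'^{1/p})$ are isomorphic over $k$.
\end{corollary}
\begin{proof}
a): Apply Lemma~\ref{section} to $A=L[U_1,\ldots,U_d]$, with $\tilde a=a$, $\eta_i=\xi_i(1+U_i)$ and the Gauss norms of radii $1$ and $\theta$, where $\max|u_i|<\theta<\lambda^{-2}$. Then substitute $u$ for $U$. The resulting endomorphism differs from the identity by an additive map of norm less than $1$. So it is isometric, and it is onto since $L$ is complete.
\sn
b): Choose $\lambda>1$ with $\lambda^2|f-f'|<\dist(f,L^p)$, and $\xi$ as in Lemma~\ref{pbasis}. By a), some automorphism sends $\xi_1\in f+L^p$ to $\xi_1+f'-f\in f'+L^p$.
\end{proof}

\subsection{Elements of finite depth}
After moving the base field, an element of finite depth can be replaced by a pure one.

\begin{proposition}\label{tube}
Let $B\supseteq k$ be complete of finite $p$-degree. Assume that $x$ has finite depth over $B$ and that $B(x)|B$ is transcendentally immediate. Then there is a finite extension $B'$ of $B$ such that $B(x)^c$ is isomorphic over $k$ either to $B'$, or to $B'(y)^c$ with $y$ pure over $B'$.
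\end{proposition}
\begin{proof}
We may assume that $x\notin\tilde B$. Then $r=\dist(x,\tilde B)$ is not attained. As $\rho$ decreases to $r$, the minimal degree of the elements of $\tilde B\cap D(x,\rho)$ is nondecreasing and bounded. So it has a constant value $N$ on some interval $(r,\rho_0]$. Choose $\rho_1\in(r,\rho_0)$ and $\alpha\in D(x,\rho_1)$ of degree $N$, with minimal polynomial $Q$. Set $B'=B(\alpha)$ and $R=|Q|_{x,\rho_1}$.

We apply Lemma~\ref{section} to $B[X]\to B'$, the norms $|\cdot|_{x,\rho_0}$ and $|\cdot|_{x,\rho_1}$, the lifts of degree less than $N$, and $\theta=R/|Q|_{x,\rho_0}<1$. A suitable $p$-basis exists by Lemma~\ref{pbasis}. We obtain a homomorphism $\sigma$ from $B'$ to the completion $A$ of $B[X]$ under $|\cdot|_{x,\rho_1}$. Consider the algebra of series $\sum a_iY^i$ over $B'$ with $|a_i|R^i\to0$, normed by $\max|a_i|R^i$. By Lemma~\ref{expand}, the map $\sum a_iY^i\mapsto\sum\tilde a_iQ^i$ is an additive isometry from this algebra onto $A$. The homomorphism $\sum a_iY^i\mapsto\sum\sigma(a_i)Q^i$ differs from it by a map of norm less than $1$, so it is an isometric isomorphism. We use it to identify the two algebras. Evaluation at $x$ now shows that $B(x)^c=B'(y)^c$ with $y=Q(x)$.

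If $y$ is algebraic over $B'$, we are done. Otherwise it suffices to find, for any $c$ algebraic over $B'$, some $c'\in B'$ with $|y-c'|<|y-c|$. Let $P\in B'[Y]\subset A$ be the minimal polynomial of $c$. Choose $h\in B[X]$ with $|P-h|_{x,\rho_1}<|P(y)|$, and $\rho\in(r,\rho_1]$ such that $h$ has no root in $D(x,\rho)$. Let $\omega$ be the continuous extension of $|\cdot|_{x,\rho}$ to $A$. Then
\begin{equation}\label{omegaP}
\omega(P)\>=\>\omega(h)\>=\>|h(x)|\>=\>|P(y)|\>.
\end{equation}

Take $\alpha'$ of degree $N$ with $|x-\alpha'|<\rho$, and write its minimal polynomial as $Q'=Q-g$. Then $\deg g<N$ and $|g|_{x,\rho_1}=|g(\alpha')|=|Q(\alpha')|\leq R$. So in $A$, the element $Q'$ differs from $Y-g(\alpha)$ by an element of norm less than $R$. By Weierstrass preparation, $Q'$ is a unit times $Y-c'$, with $c'\in B'$. Units of $A$ have constant absolute value, and $\omega(Q')>|Q'(x)|$. Therefore
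\[
\rho'\>:=\>\omega(Y-c')\> >\>|y-c'|\>.
\]
Evaluation at $\alpha'$ annihilates $Y-c'$ and is bounded by $\omega$. Hence $|H(c')|\leq\omega(H)$ for all $H\in B'[Y]$. As in the proof of Lemma~\ref{expand}, this implies that $\omega(H)=|H|_{c',\rho'}=|H|_{y,\rho'}$. Now (\ref{omegaP}) and (\ref{gauss}) give $|y-c|\geq\rho'>|y-c'|$.
\end{proof}

\subsection{Ultrapowers}
We fix a nonprincipal ultrafilter $\cU$ on $\mathbb{N}$. For a complete field $K$ with dense value group, $K^*$ denotes the ring of bounded sequences in $K$ modulo those tending to $0$ along $\cU$, valued by $\lim_\cU|a_m|$. It is a spherically complete field with value group $\mathbb{R}_{>0}$, and it has finite $p$-degree if $K$ has. If $K\subseteq L$, then we regard $K^*$ and $L$ as subfields of $L^*$, and we form composita there.

\begin{lemma}\label{ultra}
a) Let $x$ be pure over $K$ with $\dist(x,K)=r$. Then there is $c\in K^*$ with $|x-c|\leq r$. For every such $c$, the element $x-c$ is Gauss over $K^*$, of value $r$.
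\sn
b) Given $r_1,\ldots,r_l>0$, there are $\pi_1,\ldots,\pi_l\in K^*$ which are Gauss over $K$ and satisfy $|\pi_i|=r_i$.
\end{lemma}
\begin{proof}
a): Existence is clear. We have $|P(x)|=|P|_{x,r}$ for all $P\in K[X]$, hence by passing to the limit for all $P\in K^*[X]$. Since $|P|_{x,r}=|P|_{c,r}$, the assertion follows.
\sn
b): Choose $a_{i,m}\in K$ with $|a_{i,m}|=r_i\exp(\varepsilon_{i,m})$, where $0<\varepsilon_{1,m}<1/m$ and $0<\varepsilon_{i+1,m}<\varepsilon_{i,m}/m$. For large $m$, the nonzero terms of a given polynomial over $K$ have distinct values at $(a_{1,m},\ldots,a_{l,m})$. So we can take $\pi_i=(a_{i,m})_m$.
\end{proof}

Ultrapowers also give a criterion for finite depth.

\begin{lemma}\label{crit}
Take complete fields $K\subseteq B$ and a transcendentally immediate extension $B(w)|B$. If the residue field of $K^*B(w)$ is transcendental over that of $K^*B$, then $w$ has finite depth over $B$.
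\end{lemma}
\begin{proof}
Since $K^*$ has value group $\mathbb{R}_{>0}$, there is a polynomial $P$ over $K^*B\subseteq B^*$ such that $|P(w)|=1$ and the residue of $P(w)$ is transcendental over $(K^*B)v$. Represent $P$ by polynomials $P^{(m)}\in B[X]$ of degree at most $N=\deg P$.

Take $a\in\tilde B$. As $w$ does not attain its distance from $\tilde B$, there is $a'\in\tilde B$ with $\theta:=|w-a'|/|w-a|<1$. Suppose that no element of degree at most $N$ over $B$ lies in $D(w,|w-a|)$. Then (\ref{noroot}) gives $|P^{(m)}(w)-P^{(m)}(a')|\leq\theta|P^{(m)}(w)|$ for all $m$. So $P(w)$ has the same residue as $P(a')$, which is algebraic over $K^*B$. This is a contradiction.
\end{proof}

\section{Optimal approximation for unipotent groups}\label{sectapp}

\subsection{Additive polynomials}
Let $\Phi(X_1,\ldots,X_b)$ be an additive polynomial in which every variable occurs, and let $q_l$ be its degree in $X_l$. We allow $b=0$. The \textbf{principal part} $\Phi^+=\sum a_lX_l^{q_l}$ is the sum of the leading terms in the single variables. We call $\Phi$ \textbf{anisotropic} if $\Phi^+$ has no nontrivial zero over the given field.

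Over a valued field, we call $\Phi$ \textbf{residually anisotropic} if its coefficients are integral and the reduction of $\Phi^+$ has no nontrivial zero over the residue field. Set $[c]:=\max_l|c_l|^{q_l}$. Then
\begin{equation}\label{aniso}
|\Phi^+(c)|=[c]\quad\mbox{ and }\quad|\Phi(c)-\Phi^+(c)|\leq\max\{1,[c]\}^{1/p}\>.
\end{equation}
The second relation is obvious. For the first, take $c\neq0$ and discard the coordinates with $|c_l|^{q_l}<[c]$. Among the others choose $c_h$ with $q_h$ maximal, replace each $c_l$ by $c_l/c_h^{q_h/q_l}$, and pass to residues. It follows from (\ref{aniso}) that $|\Phi(c)|=[c]$ whenever $[c]>1$.

\textbf{In the remainder of this section, $E|C$ is an Abhyankar function field, where $C$ is either spherically complete of finite $p$-degree, or complete and algebraically closed.} The first case includes trivially valued perfect fields.

\begin{proposition}\label{OA}
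Let $\Phi$ be residually anisotropic over $E^c$, and take $a\in E^c$. If the distance of $a$ from the image of $\Phi$ is at most $1$, then $|a-\Phi(s)|\leq1$ for some $s\in(E^c)^b$.
\end{proposition}
\begin{proof}
By (\ref{aniso}), only arguments in a fixed bounded set are relevant. So we may assume that $a$ and the coefficients of $\Phi$ lie in $E$, and also that $b>0$.

Let $q=\max q_l$. The image $W$ of $\Phi^+$ on $E^b$ is an $E^q$-subspace of $E$. As $E|E^q$ is defectless, it has an orthogonal basis, so $W$ has an orthogonal complement $W'$ (see \cite[Section~2.4]{BGR}). Let $\psi=(\psi_l)\colon E\to E^b$ be the additive map for which $\Phi^+\psi$ is the projection onto $W$. It satisfies $[\psi(e)]\leq|e|$ and
\begin{equation}\label{semilin}
\psi_l(u^qe)\>=\>u^{q/q_l}\psi_l(e)\>.
\end{equation}
Define
\[
a_0=a\,,\qquad c_m=\psi(a_m)\,,\qquad a_{m+1}=\Phi^+(c_m)-\Phi(c_m)\,,\qquad s_m=\sum_{i<m}c_i\>.
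\]
With $\gamma_m=\max\{1,|a|\}^{1/p^m}$, we get from (\ref{aniso}) that $[c_m]\leq|a_m|\leq\gamma_m$. By induction, $a-\Phi(s_m)=a_m+e_m$ with $e_m\in W'$.

Suppose that $|e_m|>\gamma_m$ for some $m$. For every $c\in E^b$, the value $|e_m-\Phi^+(c)|=\max\{|e_m|,[c]\}$ then exceeds both $|a_m|$ and $|\Phi(c)-\Phi^+(c)|$. Hence $|a-\Phi(s_m+c)|\geq|e_m|>1$ for all $c$, contrary to our hypothesis. We conclude that
\begin{equation}\label{nested}
|a-\Phi(s_m)|\leq\gamma_m\quad\mbox{ and }\quad[s_{m+1}-s_m]\leq\gamma_m\quad\mbox{ for all }m\>.
\end{equation}

We claim that the coordinates of all $s_m$ lie in one finite dimensional $C$-subspace $V$ of $E$. Take a finitely generated $C$-algebra $A_0$ with quotient field $E$ which contains $a$ and the coefficients of $\Phi$. It is a finite module over its subring of $q$-th powers. By (\ref{semilin}), there is a nonzero $h\in A_0$ such that $A=A_0[1/h]$ is stable under all $\psi_l$. Filter $A$ by the degree in a finite set of generators. Using (\ref{semilin}) and $[C:C^q]<\infty$, we find a constant $D$ with $\deg\psi_l(e)\leq(\deg e)/q_l+D$ for all $e\in A$. Since $\Phi-\Phi^+$ has degree at most $q_l/p$ in $X_l$, there is a constant $D'$ with
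\[
\deg a_{m+1}\>\leq\>(\deg a_m)/p+D'\>.
\]
So the degrees of the $a_m$ and $c_m$ are bounded, which proves the claim.

If $C$ is spherically complete, then so is $V$. Hence there is $s\in V^b$ with $[s-s_m]\leq\gamma_m$ for all $m$. By (\ref{nested}) and (\ref{aniso}), $|a-\Phi(s)|\leq\gamma_m$ for all $m$, as required.

Now let $C$ be algebraically closed and nontrivially valued. For a Gauss transcendence basis $t$, the field $E^c$ has an orthogonal basis over $C(t)^c$. Its products with the monomials in $t$ are orthogonal over $C$. By approximation and clearing of denominators, it follows that every finite dimensional $C$-subspace of $E$ has an orthogonal basis. So for $s\in V^b$, the condition $|a-\Phi(s)|\leq1$ is a finite system $|P_i(s)|\leq\rho_i$, with polynomials $P_i$ over $C$ in the coordinates of $s$. Let $C'$ be a maximal immediate extension of $C$. The preceding argument, applied in $E\otimes_CC'$ with the tensor product norm, gives a solution $s'$ over $C'$. The values $|P_i(s')|$ lie in $|C|$. By the model completeness of algebraically closed valued fields, the system $|P_i(s)|\leq|P_i(s')|$ has a solution over $C$.
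\end{proof}

\subsection{Stabilizer chains}
A smooth connected unipotent group is \textbf{split} if it has a composition series with quotients $\Ga$. We use the following facts, for which we refer to \cite[Appendix~B]{CGP}. Split groups are affine spaces as varieties, their quotients and extensions are split, and their torsors over affine schemes are trivial. A split commutative group of exponent $p$ is a power of $\Ga$. Every smooth connected unipotent group has a split normal subgroup whose quotient receives no nonconstant morphism from the affine line. In particular, such a group is split if it is generated by images of affine spaces passing through the identity.

Let $N$ be a split unipotent group over $\Fp$ which acts linearly on $\mathbb{A}^M$ in such a way that $(nw)_i-w_i$ depends only on $n$ and $w_1,\ldots,w_{i-1}$.

\begin{lemma}\label{chain}
Take a field $\kappa$ and $\bar w\in\kappa^M$. Over $\kappa$, there are split subgroups $N=N_0\supseteq N_1\supseteq\ldots\supseteq N_M$, homomorphisms $\chi_i\colon N_{i-1}\to\Ga^{b_i}$ with kernel $N_i$, morphisms of varieties $s_i$ with $\chi_is_i=\mathrm{id}$, and anisotropic polynomials $\Phi_i$, such that
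\begin{equation}\label{chaineq}
(n\bar w)_i\>=\>\bar w_i+\Phi_i(\chi_i(n))\quad\mbox{ identically for }n\in N_{i-1}\>.
\end{equation}
The data with index $i$ can be constructed from the earlier data and $\bar w_1,\ldots,\bar w_{i-1}$.
\end{lemma}
\begin{proof}
Since $N_{i-1}$ fixes the first $i-1$ coordinates of $\bar w$, the map $n\mapsto(n\bar w)_i-\bar w_i$ is a homomorphism $N_{i-1}\to\Ga$. It vanishes on the subgroup generated by the commutators and $p$-th powers. This subgroup is split, and the quotient is a power of $\Ga$. On the quotient, the homomorphism is an additive polynomial.

Suppose that its principal part, in the variables that occur, has a nontrivial zero $c$. Choose $h$ with $c_h\neq0$ and $q_h$ maximal. The automorphism $X_h\mapsto c_hX_h$, $X_l\mapsto X_l+c_lX_h^{q_h/q_l}$ (for $l\neq h$ with $c_l\neq0$) lowers the degree in $X_h$ and keeps the other degrees. After finitely many such steps we reach an anisotropic polynomial $\Phi_i$ in some of the coordinates. Let $\chi_i$ be the projection onto these coordinates. Its kernel is split, so $s_i$ exists.
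\end{proof}

We call these data a \textbf{stabilizer chain} of $\bar w$. Its last group $N_M$ fixes $\bar w$.

Now let $\kappa$ be the residue field of a complete field $B$. The chain and $\bar w$ are defined over a finitely generated subfield of $\kappa$. This subfield is separably generated over $\Fp$, so by Hensel's Lemma it lifts to a subfield of $\cO_B$. In this way we regard $\bar w$ and the chain as objects over $\cO_B$; the $\Phi_i$ become residually anisotropic.

Fix coordinates on $N$ over $\Fp$. For $n\in N(B)$, let $\|n\|$ be the maximum of $1$ and the values of the coordinates of $n$. Thus $\|n\|=1$ means that $n\in N(\cO_B)$. Vectors are given the maximum norm. We will often use that a fixed polynomial map with integral coefficients raises such sizes at most to a fixed power. For instance, let $\theta<1$ and $w\in B^M$ with $|w_l-\bar w_l|\leq\theta$ for $l<i$. Then (\ref{chaineq}) yields
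\begin{equation}\label{error}
|(nw)_i-w_i-\Phi_i(\chi_i(n))|\>\leq\>\theta\|n\|^{e}\quad\mbox{ for }n\in N_{i-1}(B)\>,
\end{equation}
where $e$ depends only on the action.

\begin{lemma}\label{decomp}
Given the chain and $\theta<1$, there is $\varepsilon>0$ with the following property. Assume that $|w_l-\bar w_l|\leq\theta$ for $l\leq i$, that $\|n\|\leq1+\varepsilon$, and that the first $i$ coordinates of $nw$ are integral. Then $n\in N(\cO_B)\,N_i(B)$.
\end{lemma}
\begin{proof}
By induction on $i$, we have $n=on'$ with $o\in N(\cO_B)$ and $n'\in N_{i-1}(B)$. The first $i$ coordinates of $n'w=o^{-1}nw$ are integral, and $\|n'\|$ is bounded by a fixed power of $\|n\|$. If $\varepsilon$ is small, then (\ref{error}) gives $|\Phi_i(\chi_i(n'))|\leq1$. So $\chi_i(n')$ is integral by (\ref{aniso}). Hence $s_i(\chi_i(n'))\in N(\cO_B)$, and $n'\in s_i(\chi_i(n'))N_i(B)$.
\end{proof}

\subsection{Orbits}
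We call a sequence $(\nu_m)$ in $N(B)$ \textbf{fundamental} if $\|\nu_m\nu_{m'}^{-1}\|\to1$ as $m,m'\to\infty$. A sequence $(\nu'_m)$ is \textbf{equivalent} to it if $\|\nu'_m\nu_m^{-1}\|\to1$; it is then fundamental too.

\begin{theorem}\label{orbit}
Take $w\in(E^c)^M$ and a fundamental sequence $(\nu_m)$ in $N(E^c)$ with $\limsup|\nu_mw|\leq1$. Then there is an equivalent sequence $(\nu'_m)$ in $N(E^c)$ such that $|\nu'_mw|\leq1$ for all large $m$.
\end{theorem}
\begin{proof}
The hypotheses are preserved under equivalence. By induction on $i$, we show that after passing to an equivalent sequence there are integral elements $\bar w_1,\ldots,\bar w_i$ and $\theta<1$ such that
\begin{equation}\label{indhyp}
|(\nu_mw)_l-\bar w_l|\leq\theta\quad\mbox{ for }l\leq i\mbox{ and all large }m\>.
\end{equation}
The case $i=M$ proves the theorem.

Assume (\ref{indhyp}) for some $i<M$. From the residues of $\bar w_1,\ldots,\bar w_i$ we construct a stabilizer chain up to index $i+1$ and lift it. After increasing $\theta$, we may assume that the $\bar w_l$ are the chosen lifts of their residues. Fix a large $m_0$ and set $w'=\nu_{m_0}w$. By Lemma~\ref{decomp}, for $m\geq m_0$ we have $\nu_m\nu_{m_0}^{-1}=o_mn_m$ with $o_m$ integral and $n_m\in N_i(E^c)$. We replace $\nu_m$ by $n_m\nu_{m_0}$. By choosing $m_0$ large, we can make $\sup_m\|n_m\|$ as close to $1$ as we wish, while $\theta$ and the chain remain fixed.

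Write $\Phi,\chi,s$ for the data with index $i+1$, and $c_m=\chi(n_m)$. By (\ref{error}),
\[
\limsup|w'_{i+1}+\Phi(c_m)|\>\leq\>1\>.
\]
Proposition~\ref{OA} gives $c$ such that $\bar w_{i+1}:=w'_{i+1}+\Phi(c)$ is integral. It follows that $\limsup|\Phi(c-c_m)|\leq1$, and hence $\limsup[c-c_m]\leq1$ by (\ref{aniso}). Set
\[
n'_m=s(c-c_m)\,n_m\quad\mbox{ and }\quad\nu'_m=n'_m\nu_{m_0}\>.
\]
The sequence $(\nu'_m)$ is equivalent to $(\nu_m)$. Moreover, $n'_m\in N_i(E^c)$ and $\chi(n'_m)=c$, and $\limsup\|n'_m\|$ is bounded by a fixed power of $\sup\|n_m\|$. Applying (\ref{error}) to the first $i+1$ coordinates of $n'_mw'$, we obtain (\ref{indhyp}) for $i+1$ and $(\nu'_m)$, with a new $\theta<1$.
\end{proof}

\section{Finite extensions of pure fields}\label{sectmain}
This section is devoted to the proof of the following result.

\begin{theorem}\label{MT3}
Every finite extension of a pure field of length $n$ is pure of length at most $n$.
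\end{theorem}

We use induction on $n$. Let $K_0|k$ be an Abhyankar function field. A finite separable extension of $K_0^c$ is the completion of a finite extension of $K_0$, by Krasner's Lemma. A purely inseparable extension of degree $p$ is isomorphic to such a completion, by Corollary~\ref{perturb}\,b). This settles the case $n=0$.

\textbf{From now on, let $n\geq1$ and assume the theorem for all smaller lengths.} Together with Proposition~\ref{tube}, this assumption gives:

\begin{lemma}\label{step}
Let $B$ be pure of length $l<n$. If $x$ has finite depth over $B$ and $B(x)|B$ is transcendentally immediate, then $B(x)^c$ is pure of length at most $l+1$.
\end{lemma}

\subsection{Frames}
Take a pure field $L=K_0(x_1,\ldots,x_n)^c$ and an extension $F=L(f^{1/p})$ with $f\in L\setminus L^p$. We will show that $F$ is pure of length at most $n$. By Lemma~\ref{pure}\,a) and Corollary~\ref{perturb}\,b), we may assume that $f$ is a polynomial in $x_1,\ldots,x_n$ over $K_0$. We set
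\[
x_{n+1}=f^{1/p}\,,\qquad L_j=K_0(x_1,\ldots,x_j)^c\,,\qquad r_i=\dist(x_i,L_{i-1})>0
\]
for $0\leq j\leq n$ and $1\leq i\leq n+1$. The value group of $L_0$ is dense, and we work in $F^*$. Using Lemma~\ref{ultra}\,b), we fix $\pi_1,\ldots,\pi_{n+1}\in L_0^*$ which are Gauss over $L_0$ and satisfy $|\pi_i|=r_i$.

A \textbf{frame of level $j$} is a family of polynomials $c_i$ over $L_j^*$, for $j<i\leq n+1$, such that the elements
\[
y_i\>=\>\bigl(x_i-c_i(x_{j+1},\ldots,x_{i-1})\bigr)/\pi_i
\]
are integral. In other words, the distances $r_i$ are approached by polynomials of bounded degree over $L_j$. A frame of level $n$ exists by the definition of $r_{n+1}$.

Take a frame of level $j$. For $i\leq n$, Lemma~\ref{ultra}\,a) shows that $y_i$ is Gauss of value $1$ over $L_{i-1}^*$. Consequently,
\begin{equation}\label{ygauss}
y_{j+1},\ldots,y_n\ \mbox{ are Gauss over }L_j^*\mbox{, of value }1\>.
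\end{equation}

Give the variables $X_{j+1},\ldots,X_{n+1}$ positive weights which grow so fast that $c_i$ has weighted degree at most that of $X_i$. Let $N$ be the group of all automorphisms
\[
X_i\>\longmapsto\>X_i+d_i(X_{j+1},\ldots,X_{i-1})\qquad(j<i\leq n+1)
\]
of affine space in which the $d_i$ satisfy the same degree bounds. It is a split unipotent group over $\Fp$, with the coefficients of the $d_i$ as coordinates. It acts by $\nu G=G\circ\nu^{-1}$ on the polynomials of any bounded weighted degree. If we order the monomials lexicographically, this action has the form required in Section~\ref{sectapp}.

Consider the point $\xi=(x_i/\pi_i)_{j<i\leq n+1}$ and the polynomial
\[
G\>=\>X_{n+1}^p-\pi_{n+1}^{-p}\,f(x_1,\ldots,x_j,\pi_{j+1}X_{j+1},\ldots,\pi_nX_n)\>,
\]
which vanishes at $\xi$. The frame defines an element $\nu\in N(L_j^*)$ with $\nu(\xi)=(y_i)$. We have
\[
\nu G\>=\>X_{n+1}^p-H(X_{j+1},\ldots,X_n)\,,\quad\mbox{ where }\ H(y_{j+1},\ldots,y_n)=y_{n+1}^p\>.
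\]
By (\ref{ygauss}), $H$ has integral coefficients. Let $\bar H$ be its reduction over $\kappa=L_j^*v$. We call the frame \textbf{rigid} if no $\kappa$-subgroup of $N$ isomorphic to $\Ga$ fixes $X_{n+1}^p-\bar H$.

\subsection{Rigid frames}
\begin{proposition}\label{rigid}
If there is a rigid frame of level $j$, then $j\geq1$ and there is a frame of level $j-1$.
\end{proposition}
\begin{proof}
We first define an Abhyankar function field $E|C$ inside $L_j^*$. If $j\geq1$, we take $C=L_{j-1}^*$ and $E=C(x_j)$. By Lemma~\ref{ultra}\,a), $E=C(T)$, where $T=(x_j-c)/\pi_j$ is Gauss of value $1$ for a suitable $c\in C$. If $j=0$, we take $C=k^c$ and $E=CK_0(\pi_1,\ldots,\pi_{n+1})$. In both cases, $E|C$ is as in Section~\ref{sectapp}, and $E^c$ contains $L_j$ and all $\pi_i$. In particular, $G$ has its coefficients in $E^c$.

Represent each $c_i$ by a sequence of polynomials $c_{i,m}$ over $L_j$ with the same monomials. Choose a subsequence along which $\limsup_m|x_i-c_{i,m}(x)|\leq r_i$ for all $i$. Let $\nu_m\in N(E^c)$ be defined like $\nu$, with $c_{i,m}$ in place of $c_i$ and with the same $\pi_i$. The $i$-th component of $\nu_m\nu^{-1}$ is $X_i+d_{i,m}$, where
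\[
d_{i,m}(y_{j+1},\ldots,y_{i-1})\>=\>\bigl(c_i(x)-c_{i,m}(x)\bigr)/\pi_i\>.
\]
By (\ref{ygauss}), it follows that $\|\nu_m\nu^{-1}\|\to1$. So $(\nu_m)$ is fundamental, and since $\nu G$ is integral, $\limsup|\nu_mG|\leq1$.

Theorem~\ref{orbit} now provides elements $\nu'\in N(E^c)$ such that $\nu'G$ is integral and $\|\nu'\nu^{-1}\|$ is arbitrarily close to $1$. Take a stabilizer chain of $X_{n+1}^p-\bar H$ over $\kappa$. Its last group is split and fixes this polynomial, so it is trivial by rigidity. We apply Lemma~\ref{decomp} over $L_j^*$ to the vector $\nu G$ and the element $\nu'\nu^{-1}$. It shows that $\nu'\nu^{-1}$ is integral. Hence so is $\nu'(\xi)$. We have proved:
\begin{equation}\label{overE}
\mbox{there is a frame $(c'_i)$ of level $j$ with coefficients in $E^c$.}
\end{equation}

Suppose that $j=0$. Then $|x_1-c'_1|\leq r_1$ with $c'_1\in L_0(\pi)^c$. We may assume that $c'_1=P(\pi)/Q(\pi)$, where $P$ and $Q$ are polynomials over $L_0$. Let $Q_\alpha\pi^\alpha$ be a term of maximal value in $Q(\pi)$. As $\pi$ is Gauss, every $a\in L_0$ satisfies
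\[
|P_\alpha/Q_\alpha-a|\>\leq\>|c'_1-a|\>\leq\>|x_1-a|\>.
\]
Hence $|x_1-P_\alpha/Q_\alpha|\leq r_1$, which contradicts the purity of $x_1$.

So $j\geq1$. It remains to make the coefficients in (\ref{overE}) polynomial in $T$. We first observe:
\begin{equation}\label{polypart}
\mbox{if $a\in E^c$ and $\dist(a,C[T])\leq r$, $r>0$, then $|a-h|\leq r$ for some $h\in C[T]$.}
\end{equation}
Indeed, we may assume that $a=P/Q$ with $P,Q\in C[T]$. Weierstrass division in the Tate algebra $C\langle T\rangle$ gives $P=P_1Q+P_2$, where $|P-hQ|=\max\{|P_1-h||Q|,|P_2|\}$ for all $h\in C\langle T\rangle$. So $P_1$ is a best approximation to $a$ in $C\langle T\rangle$, and a long enough truncation of $P_1$ satisfies (\ref{polypart}).

Now we show by induction on $i$ that $x_i$ is within $r_i$ of an element of $C[x_j,\ldots,x_{i-1}]$. For $i=j$ this holds by the choice of $c$. Assume it for all smaller indices, and let $T,y'_{j+1},\ldots,y'_{i-1}$ be the corresponding normalized differences. By Lemma~\ref{ultra}\,a), the $y'_l$ are Gauss of value $1$ over $E^c$. Write $c'_i(x)$ as a polynomial in them over $E^c$. The ring $K_0[x_1,\ldots,x_{i-1}]$ is dense in $L_{i-1}$ and lies in $C[T][y'_{j+1},\ldots,y'_{i-1}]$. So $x_i$, and hence $c'_i(x)$, has distance at most $r_i$ from the latter ring. It follows that each coefficient of $c'_i(x)$ has distance at most $r_i$ from $C[T]$. Replacing these coefficients according to (\ref{polypart}) completes the induction. The result is a frame of level $j-1$.
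\end{proof}

Starting from level $n$, we conclude that there is a frame which is not rigid.

\subsection{Frames that are not rigid}
\begin{proposition}\label{nonrigid}
If there is a frame which is not rigid, then $F$ is pure of length at most $n$.
\end{proposition}
\begin{proof}
Let $j$ be the level of the frame, and set $B=L_j$. There is a nontrivial homomorphism $\Ga\to N$ over $\kappa$ whose image fixes $X_{n+1}^p-\bar H$. We first transfer this symmetry to $B$.

The homomorphism and $\bar H$ are defined over a finitely generated subring $R\subseteq\kappa$. After enlarging $R$, we may assume that it is standard \'etale over a polynomial ring $\Fp[a_1,\ldots,a_l]$. Represent the $a_i$ and the generator of the \'etale extension by sequences in $B$. For $\cU$-almost all $m$, Newton's method corrects the $m$-th representative of the generator to an exact root of its equation, by an amount whose value is bounded by a constant less than $1$. So we obtain homomorphisms $\tau_m\colon R\to B$ whose limit $R\to\cO_{B^*}$ lifts the inclusion of $R$ in $\kappa$. Let $H_m=\tau_m(\bar H)$. For almost all $m$, the polynomial $X_{n+1}^p-H_m$ is fixed by a nontrivial homomorphism $\Ga\to N$ over $B$.

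Represent $c_i$ and $\pi_i$ by sequences $c_{i,m}$ and $\pi_{i,m}$ over $B$, and set
\[
y_{i,m}=\bigl(x_i-c_{i,m}(x)\bigr)/\pi_{i,m}\,,\qquad g_m=y_{n+1,m}^p\,,\qquad h_m=H_m(y_{j+1,m},\ldots,y_{n,m})\>.
\]
Then $g_m,h_m\in L$ and $F=L(g_m^{1/p})$. The limit of the $H_m$ has the same reduction as $H$, and $H(y_{j+1},\ldots,y_n)=y_{n+1}^p$. Therefore
\[
\lim_\cU|g_m-h_m|\><\>1\>=\>\lim_\cU\dist(g_m,L^p)\>.
\]
By Corollary~\ref{perturb}\,b), we can fix $m$ such that $F$ is isomorphic to $F'=L(h_m^{1/p})$ and the above homomorphism is nontrivial.

The field $F'$ is the completion of
\[
W\>=\>B(y_{j+1,m},\ldots,y_{n,m},h_m^{1/p})\>,
\]
which is the function field of the integral hypersurface $X_{n+1}^p=H_m$ over $B$. The group $\Ga$ acts on this hypersurface. The action is nontrivial: it changes some $X_i$ by a nonzero polynomial in the group parameter and $X_{j+1},\ldots,X_{i-1}$, and these coordinates are algebraically independent on the hypersurface. A domain with a nontrivial action of $\Ga$ becomes a polynomial ring in one variable over its invariants after one invariant is inverted (see \cite[Section~2]{CML}). Hence
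\[
W\>=\>W_1(u)\>,
\]
where $W_1|B$ is a function field of transcendence degree $s-1$, with $s=n-j\geq1$.

Choose a transcendence basis $w_1,\ldots,w_{s-1}$ of $W_1|B$, and set $w_s=u$. In $F'^*$, the compositum $B^*W$ is a finite extension of $B^*(x_{j+1},\ldots,x_n)$. So by (\ref{ygauss}), its residue field has transcendence degree $s$ over $B^*v$. It is also algebraic over $B^*(w_1,\ldots,w_s)$. Consequently, each of the $s$ extensions
\[
B^*(w_1,\ldots,w_i)\,|\,B^*(w_1,\ldots,w_{i-1})
\]
has a transcendental residue field extension. This remains true after completing the smaller field or replacing it by a finite extension. As $F'|B$ is transcendentally immediate, Lemma~\ref{crit} shows that $w_i$ has finite depth over $B(w_1,\ldots,w_{i-1})^c$ for $i<s$, and that $u$ has finite depth over $W_1^c$.

By Lemma~\ref{step}, $B(w_1,\ldots,w_{s-1})^c$ is pure of length at most $j+s-1=n-1$. By the induction hypothesis, so is its finite extension $W_1^c$. One more application of Lemma~\ref{step} shows that $F'=W_1^c(u)^c$ is pure of length at most $n$.
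\end{proof}

\subsection{Proof of Theorem~\ref{MT3}}
By Propositions~\ref{rigid} and~\ref{nonrigid} and the induction hypothesis, the pure fields of length at most $n$ are closed under finite purely inseparable extensions. To reduce to this case, we use the following result of Temkin \cite[Section~3.2]{Te2}. After a finite purely inseparable extension of the ground field, a point of type $4$ on a smooth analytic curve lies in a disc which is split over a finite extension. In terms of fields, this gives:

\begin{theorem}[Temkin]\label{temkin}
Let $B$ be complete, $x$ pure over $B$, and $F_0$ a finite separable extension of $B(x)^c$. Then there are a finite purely inseparable extension $B_1|B$ and a finite extension $B_2|B_1$ such that $F_0B_1=B_2(w)^c$ for some $w$.
\end{theorem}

Let $L=B(x)^c$, where $B$ is pure of length $n-1$ and $x$ is pure over $B$. Take a finite extension $F|L$ with maximal separable subextension $F_0$, and apply Theorem~\ref{temkin}. The field $B_2$ is pure of length at most $n-1$, by induction.

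The extension $B_2(w)|B_2$ is transcendentally immediate. Its completion contains $x$, which is pure over $B_2$. So by Lemma~\ref{ultra}\,a), the residue field of $B_2^*(w)$ is transcendental over that of $B_2^*$. Lemma~\ref{crit} shows that $w$ has finite depth over $B_2$, and Lemma~\ref{step} shows that $F_0B_1$ is pure of length at most $n$.

Since $k$ is perfect, $(F_0B_1)^q$ is pure of the same length for every power $q$ of $p$. For large $q$, it is a subfield of $F$ over which $F$ is finite and purely inseparable. Hence $F$ is pure of length at most $n$. \qed

\section{Valued function fields of finite depth}

\begin{proposition}\label{fdpure}
If $F|k$ has finite depth, then $F^c$ is pure.
\end{proposition}
\begin{proof}
In view of Theorem~\ref{MT3}, it suffices to show that $B(x)^c$ is pure if $B$ is pure and $x$ has finite depth over $B$. If $B(x)|B$ is transcendentally immediate, this follows from Proposition~\ref{tube} and Theorem~\ref{MT3}. Otherwise, $B(x)$ is a finite extension of $B(t)$ for a Gauss element $t$. By Lemma~\ref{pure}\,c), $B(t)^c$ is pure, with $K_0(t)$ in place of $K_0$. So Theorem~\ref{MT3} applies again.
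\end{proof}

It remains to return from $F^c$ to $F$. We say that a finitely generated extension $B'|B$ of valued fields is \textbf{uniformizable} if every finite subset of $\cO_{B'}$ lies in a smooth $\cO_B$-subalgebra of $\cO_{B'}$ with quotient field $B'$.

This property is transitive (cf.\ \cite{KK2}). Indeed, a smooth $\cO_B$-subalgebra $S$ descends to a smooth $R$-algebra $S_R$, for every large enough member $R$ of a directed family of subrings with union $\cO_B$. By flatness, $S_R$ embeds in $S$, and $S$ is the union of the $S_R$.

If $B'|B$ is finite separable and $B'^h|B^h$ is unramified, then $\cO_{B'}$ is a localization of an \'etale $\cO_B$-algebra \cite[Chapitre~X]{Ra}. So $B'|B$ is uniformizable. The case $B_1=B^c$ of the next lemma goes back to \cite{KK2}.

\begin{lemma}\label{smoothstep}
Let $x$ be transcendental over the nontrivially valued field $B$, with $|x|\leq1$. Let $B_1$ be a finite unramified extension of $B^c$ whose residue field is $Bv(xv)$. Assume that for every $a\in\tilde B$ there is $c\in B_1$ with $|x-c|<|x-a|$. Then $B(x)|B$ is uniformizable.
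\end{lemma}
\begin{proof}
Take finitely many nonzero $P\in B[X]$. Choose $c\in B_1$ and $\rho$ with $|x-c|<\rho<1$ such that none of them has a root in $D(x,\rho)$. After changing $c$ slightly, we may assume that it is a root of a monic $Q\in\cO_B[X]$ whose reduction is the minimal polynomial of $xv$. Then $c$ has minimal degree over $B$ in $D(x,\rho)$. As the reduction of $Q$ is separable, $|Q'(x)|=1$, $|Q|_{x,\rho}=\rho$ and $|Q(x)|=|x-c|$. By hypothesis, the last value lies in $|B_1^\times|=|B^\times|$. Choose $\pi\in B$ of this value, and set
\[
S\>=\>\cO_B[\,x,\,Q(x)/\pi,\,1/Q'(x)\,]\>\cong\>\bigl(\cO_B[X,Y]/(\pi Y-Q)\bigr)[1/Q']\>.
\]
This is a smooth $\cO_B$-subalgebra of $\cO_{B(x)}$.

Write $P=\sum g_iQ^i$, and choose $b\in B$ with $|b|=|P(c)|=|P(x)|$. The value $|g_i(c)|$ is the largest value of a coefficient of $g_i$. So Lemma~\ref{expand} shows that $g_i\pi^i/b\in\cO_B[X]$ for all $i$. Hence $P(x)/b$ lies in $S$ and has value $1$. After inverting these elements, $S$ contains every integral quotient of two of the given $P(x)$.
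\end{proof}

\begin{proof}[Proof of Theorem~\ref{MT2}]
By Proposition~\ref{fdpure}, $F^c=K(x_1,\ldots,x_n)^c$, where $K=K_0^c$ and the $x_i$ are successively pure. The group $|K^\times|/|k^\times|$ is free of finite rank, and $kv$ is perfect. So we can choose a Gauss transcendence basis $t$ of $K_0|k$ such that $k(t)$ has the same value group as $K$ and $Kv|k(t)v$ is separable. By the Generalized Stability Theorem, $K|k(t)^c$ is unramified. Let $\alpha\in\cO_K$ be such that $\alpha v$ generates the residue field extension. If $n\geq1$, we replace $x_1$ by $\alpha+\pi x_1$, where $\pi\in K^\times$ and $|\pi x_1|<1$.

We claim that $t,x_1,\ldots,x_n$ is a $p$-basis of $F^c$. These elements generate $F^c$ over its $p$-th powers, and the derivations $\partial/\partial t_i$ are bounded on $K$. Let $x$ be pure over $B$, with distance $r$. Then $\partial/\partial x$ is bounded on $B(x)$ by (\ref{noroot}). Extend a derivation $D$ of $B$ of finite norm $\|D\|$ by $Dx=0$. For $P\in B[X]$ and $c\in B$ sufficiently close to $x$,
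\[
|D(P(x))|\>=\>\Bigl|\sum_iD(P_i(c))(x-c)^i-P'(x)Dc\Bigr|\>\leq\>\|D\|\,\frac{|x|}{r}\,|P(x)|\>.
\]
So the extension is bounded on $B(x)$. Hence all partial derivatives with respect to $t,x_1,\ldots,x_n$ extend to $F^c$, which proves the claim.

Since $F$ is dense in $F^c$, Corollary~\ref{perturb}\,a) gives an automorphism of $F^c$ which moves this $p$-basis into $F$. Replacing $K$, $t$ and the $x_i$ by their images, we may assume that $t,x_1,\ldots,x_n\in F$. We extend them to a $p$-basis $t,x_1,\ldots,x_s$ of $F$, which is a separating transcendence basis of $F|k$. If $n=0<s$, we replace $x_1$ by $a^p+\pi^px_1$, where $a\in\cO_F$ has a residue generating $Kv|k(t)v$, and $\pi\in F^\times$ satisfies $|\pi^px_1|<1$. We also multiply $x_2,\ldots,x_s$ by $p$-th powers from $k(t)$ to make them integral.

If $s\geq1$, then $x_1v$ generates $Kv|k(t)v$, so $K\subseteq k(t,x_1)^c$ by Hensel's Lemma. For $i\leq n$, the element $x_i$ is pure over $K(x_1,\ldots,x_{i-1})^c$. For $i>n$, it lies in this field and is transcendental over $k(t,x_1,\ldots,x_{i-1})$. Thus Lemma~\ref{smoothstep} applies to $x_i$ over $B=k(t,x_1,\ldots,x_{i-1})$, with $B_1=K$ for $i=1$ and $B_1=B^c$ for $i>1$. Hence $F_1=k(t,x_1,\ldots,x_s)$ is uniformizable over $k(t)$.

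The extension $F|F_1$ is finite and separable, and $F^c=KF_1^c$ is unramified over $F_1^c$. A henselian field of rank one and its completion have the same finite separable extensions, by Krasner's Lemma. Therefore $F^h=K_1(x_1,\ldots,x_s)^h$, where $K_1\subseteq F^h$ is a finite unramified extension of $k(t)$ with completion $K$. In particular, $F|F_1$ is uniformizable, and hence so is $F|k(t)$.

Each $x_i$ is either pure over $K_1(x_1,\ldots,x_{i-1})$ or a transcendental element of its completion. In both cases it is a limit of a pseudo Cauchy sequence of transcendental type. Finally, if $F|k$ is immediate, then $t$ is empty and $K_1=k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MT1}]
Take $t$ as in Theorem~\ref{MT2}. The fields $F$ and $k(t)$ have the same value group, so each $z\in Z$ is a product $b_zu_z$ with $b_z\in\cO_{k(t)}$ and $u_z\in\cO_F^\times$. Choose a smooth $\cO_{k(t)}$-algebra $S\subseteq\cO_F$ with quotient field $F$ which contains all $u_z^{\pm1}$.

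By \cite[Theorem~1.1]{KK1}, Theorem~\ref{MT1} holds for the Abhyankar function field $k(t)$. So there is a smooth $k$-algebra $R_0\subseteq\cO_{k(t)}$ with quotient field $k(t)$ in which the $b_z$ are units times monomials at the center. We can take it so large that $S$ descends to a smooth $R_0$-algebra $R\subseteq S$ containing all $u_z^{\pm1}$. Then $R$ is smooth over $k$ and has quotient field $F$. By smoothness, a regular system of parameters of $R_0$ at the center extends to one of $R$.
\end{proof}

As a further consequence, valuations of finite depth are given by generalized power series, without the hypotheses on value group and residue field in \cite{Ka}.

\begin{corollary}
In the situation of Theorem~\ref{MT1}, the valued field $F$ embeds in the field of generalized power series with coefficients in $Fv$ and exponents in the value group of $F$.
\end{corollary}
\begin{proof}
The field $k(t)$ embeds, and so does $K_1$ by Hensel's Lemma. The power series field is maximal, so the embedding extends to $x_1,\ldots,x_s$ in turn, by \cite[Theorem~2]{Ka}. It then extends to the henselization.
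\end{proof}

We close by showing that finite depth does not bound the defect.

\begin{example}\label{ex}
Let $k$ be countable, perfect and trivially valued. Take $K_0=k(t_1,t_2)$ with $|t_1|$ and $|t_2|$ multiplicatively independent, and $a_m\in K_0$ whose values decrease strictly to $1$. Each sequence $(e_i)$ of zeros and ones defines a nest of balls $D(\sum_{i<m}e_ia_i,|a_m|)$, and distinct nests have disjoint intersections. So for any countable valued field $B\supseteq K_0$, the intersection of some nest does not meet $\tilde B$. An element of this intersection is pure over $B$.

By iteration we obtain, for every $n$, a valuation of finite depth and transcendence defect $n$ on $F=K_0(x_1,\ldots,x_n)$. We saw above that $F^c$ has $p$-degree $n+2$. So the extension $(F^c)^{1/p}|F^c$ has defect $p^n$, and for $n\geq1$ the field $F$ does not lie in the completion of an Abhyankar subfield. Theorem~\ref{MT1} applies to every finite extension of $F$.
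\end{example}

\end{document}
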